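\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\a{{\mathfrak{a}}} \def\b{{\mathfrak{b}}} \def\C{{\mathfrak{c}}}
\def\m{{\mathfrak{m}}} \def\n{{\mathfrak{n}}} \def\p{{\mathfrak{p}}}
\def\q{{\mathfrak{q}}} \def\rr{{\mathfrak{r}}} \def\ft{{\mathfrak{t}}}
\def\F{{\mathbb{F}}} \def\Q{{\mathbb{Q}}}
\def\Hom{{\mathrm{Hom}}} \def\Ext{{\mathrm{Ext}}} \def\Ann{{\mathrm{Ann}}}
\def\wh{\widehat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section] \newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition} \newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition} \newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark} \newtheorem{rmk}[thm]{Remark}

\title{On the test ideals of three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The test ideal $\tau(R)$ of a ring of prime characteristic was conjectured
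to be equal to the big test ideal $\tilde{\tau}(R)$. Over every perfect field
of prime characteristic, we construct a three-dimensional affine domain $R$
such that $\tau(R)$ commutes with all localizations and completions and yet
$\tau(R)\ne\tilde{\tau}(R)$. Thus a completely stable test element need not
be a big test element. We also show that $\tau(R)$ need not commute with
completion, nor with localization, in dimension three. None of these
phenomena occurs for domains of smaller dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be an F-finite reduced ring of characteristic $p>0$. Tight closure
theory attaches two ideals to $R$. The test ideal $\tau(R)$ of Hochster and
Huneke \cite{HH2} consists of the elements which kill the tight closure of
zero in every finitely generated module. The big test ideal
$\tilde{\tau}(R)\subseteq\tau(R)$ consists of those which do so in every
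module. The big test ideal commutes with localization and completion, and
Lyubeznik and Smith \cite{LS2} conjectured that $\tau(R)=\tilde{\tau}(R)$.
Hara and Takagi \cite{HT} call this equality condition $(*)$, more generally
for the ideals $\tau(\a^t)$ of \cite{HY}. It is the standing hypothesis of
their theorems on localization, completion and finite homomorphisms.

Condition $(*)$ is known for positively graded rings over a field \cite{LS1},
for isolated singularities \cite{LS2}, for $\Q$-Gorenstein rings \cite{AM},
\cite{HY}, and for numerically $\Q$-Gorenstein rings \cite{T}. It is also
known under various finiteness assumptions on the anti-canonical algebra
\cite{CEMS}, \cite{AP}, \cite{AHP}. In dimension three, Williams \cite{W}
proved that $\tau(R)=R$ implies $\tilde{\tau}(R)=R$. In the other direction,
Brenner and Monsky \cite{BM} showed that tight closure itself does not commute
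with localization, but this does not decide the corresponding question for
$\tau(R)$.

In this paper, we show that condition $(*)$ fails already for the unit ideal
of a three-dimensional domain. It fails even if one grants everything that it
predicts about localization and completion, and these predictions fail as
well. Let $k$ be any perfect field of characteristic $p>0$; it may be finite,
or algebraically closed and uncountable. We construct the following
three-dimensional domains.
\begin{enumerate}
\item A finitely generated $k$-algebra $R$ such that $\tau(R)$ commutes with
localization and completion at every prime ideal, while
$\tau(R)/\tilde{\tau}(R)$ is a nonzero module of finite length (Theorem
\ref{stable}). This ring has a completely stable test element which is not a
big test element.
\item A local ring $R$, essentially of finite type over $k$, with
$\tau(R)\wh{R}\ne\tau(\wh{R})$ (Theorem \ref{com}).
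\item A complete local ring $R$ with a prime ideal $P$ such that
$\tau(R)R_P\ne\tau(R_P)$ (Theorem \ref{loc}).
\end{enumerate}
By (2) and (3), condition $(*)$ cannot be removed from \cite[Propositions 3.1
and 3.2]{HT}. Three is the least possible dimension in each case
(Proposition \ref{dimtwo}). Our rings are not normal, and we assert nothing
about normal rings of dimension three or about weak F-regularity.

Our starting point is the description of $\tilde{\tau}(R)$ by $R$-linear maps
$R^{1/p^e}\to R$ in \cite[Lemma 2.1]{HT}. Allowing other targets for these
maps, we express both test ideals in terms of the conductor of a finite
birational extension $R\subseteq S$ (Lemma \ref{key}). Every nonzero ideal of
our ring $S$ is isomorphic to such a conductor, so the problem becomes one
about ideals of $S$.

The main ingredient is an explicit ideal of $S=B[t]$, where $B$ is a
two-dimensional normal graded complete intersection (Theorem \ref{main}). It
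comes from a rank two bundle on $\mathbb{P}^1$ with parabolic structure at
four points, depending on the parameter $t$. A $2\times2$ matrix identifies
the general member of this family with a twist of its own Frobenius pull-back,
which makes it strongly semistable. At $t=0$ the matrix degenerates, and it
then produces a destabilizing section modulo every power of $t$. The action of
Frobenius on data attached to four linear forms was studied by Monsky and
Teixeira \cite{MT}, and the use of a generically strongly semistable family to
obtain counterexamples in tight closure theory goes back to \cite{BM}. The
degeneration at $t=0$ is modeled on the $t$-motive \cite{An} of an ordinary
Drinfeld module of characteristic $t$. The proofs below use none of these
theories.

\section{Preliminaries}

All rings, except for the perfect closures in Section 3, are reduced,
Noetherian and F-finite of characteristic $p>0$. The letter $Q$ always stands
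for a power of $p$, and $R^{\circ}$ is the complement of the union of the
minimal primes of $R$.

\begin{dfn}
An element $z$ of an $R$-module $M$ belongs to the {\it tight closure} $0^*_M$
if there is $d\in R^{\circ}$ such that $d^{1/Q}\otimes z=0$ in
$R^{1/Q}\otimes_RM$ for all large $Q$. Let $E$ be the direct sum of the
injective envelopes of the simple $R$-modules. We put
$$\tau(R)=\bigcap_M\Ann_R(0^*_M),\qquad \tilde{\tau}(R)=\Ann_R(0^*_E),$$
where $M$ ranges over the finitely generated $R$-modules. The elements of
$\tau(R)\cap R^{\circ}$ are the {\it test elements}, and those of
$\tilde{\tau}(R)\cap R^{\circ}$ are the {\it big test elements}. A test element
is {\it completely stable} if it remains a test element in the completion of
every local ring of $R$.
\end{dfn}

\begin{dfn}
Let $N$ be a finitely generated $R$-module. For $d\in R^{\circ}$, let $T_d(N)$
be the set of finite sums of elements $\phi(d^{1/Q})$, where $Q\ge1$ and
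$\phi\in\Hom_R(R^{1/Q},N)$. This is a submodule of $N$. We put
$$T(N)=T_R(N)=\bigcap_{d\in R^{\circ}}T_d(N).$$
\end{dfn}

Clearly $T$ is a functor and commutes with finite direct sums. We will use the
following standard facts; see also \cite{Ho} and \cite{ST}.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item We have $\tilde{\tau}(R)=T(R)$, and this ideal commutes with localization
and completion (\cite{LS2}, \cite[Lemma 2.1 and Section 3]{HT}).
\item If $c\in R^{\circ}$ and $R_c$ is regular, then some power of $c$ is a big
test element (\cite{HH1}). If $c$ is a big test element, then $z\in0^*_M$ if
and only if $c^{1/Q}\otimes z=0$ for all $Q$.
\item In the definition of $\tau(R)$ it suffices to take the finitely generated
submodules $M$ of $E$ (\cite[Section 8]{HH2}). In particular, an element of $R$
lies in $\tau(R)$ if and only if it lies in $\tau(R_\m)$ for every maximal
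ideal $\m$.
\end{enumerate}

\begin{lem}\label{Tc}
If $c$ is a big test element, then $T(N)=T_c(N)$. Consequently, $T$ commutes
with localization and completion.
\end{lem}

\begin{proof}
Given $d\in R^{\circ}$, write $c=\sum_i\psi_i(d^{1/Q_i})$ with
$\psi_i\in\Hom_R(R^{1/Q_i},R)$. Taking $Q$-th roots, we get
$\phi(c^{1/Q})=\sum_i(\phi\circ\psi_i^{1/Q})(d^{1/QQ_i})$ for every
$\phi\in\Hom_R(R^{1/Q},N)$. Hence $T_c(N)\subseteq T_d(N)$. The last assertion
follows from (a) and the F-finiteness of $R$.
\end{proof}

\begin{dfn}
For a finitely generated module $N$ over a local ring $(R,\m)$, we put
$$\wh{T}(N)=\varprojlim_n T(N/\m^nN)\subseteq\wh{N}.$$
\end{dfn}

This is an $\wh{R}$-submodule containing $T(N)$, and it can be computed with
any filtration cofinal with the $\m$-adic one. The modules $T(N/\m^nN)$ have
finite length, so they satisfy the Mittag-Leffler condition. In particular,
the image of $\wh{T}(N)$ in $N/\m^nN$ equals the image of $T(N/\m^{n'}N)$ for
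all $n'\gg n$.

\begin{lem}\label{fin}
If $(R,\m)$ is local, then $\tau(\wh{R})=\wh{T}(R)$ and
$\tau(R)=\wh{T}(R)\cap R$.
\end{lem}

\begin{proof}
Let $c$ be a big test element of $R$, and hence of $\wh{R}$. Put
$E_n=(0:_E\m^n)$. The Matlis dual of $R^{1/Q}\otimes_RE_n$ is
$\Hom_R(R^{1/Q},R/\m^n)$. By (b), $0^*_{E_n}$ is therefore the annihilator in
$E_n$ of the ideal $T_c(R/\m^n)$ of $R/\m^n$. By duality, the annihilator of
$0^*_{E_n}$ in $R/\m^n$ is $T_c(R/\m^n)=T(R/\m^n)$. This ideal is the same over
$R$ and over $\wh{R}$, and both formulas follow from (c).
\end{proof}

\section{A description of test ideals by the conductor}

The next lemma moves the comparison of the two test ideals to an extension
ring, where it concerns only the module structure of the conductor.

\begin{lem}\label{key}
Let $(R,\m)$ be a local domain and $R\subseteq S$ a finite birational extension
with conductor $\C=(R:S)$. Then
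$$\tilde{\tau}(R)=T_S(\C)\qquad\text{and}\qquad
\tau(\wh{R})=\prod_{\n}\wh{T}(\C_\n).$$
Here $\n$ ranges over the maximal ideals of $S$, each $\C_\n$ is regarded as an
$S_\n$-module, and $\C\wh{R}$ is identified with $\prod_\n\C\wh{S}_\n$.
\end{lem}

\begin{proof}
We claim that, for a finitely generated $R$-module $N$, evaluation at $1$ maps
$T_S(\Hom_R(S,N))$ onto $T_R(N)$. Choose nonzero elements $b\in\C$ and
$c\in\tilde{\tau}(R)\cap\tilde{\tau}(S)$. By adjunction and Lemma \ref{Tc}, the
image in question consists of the sums of elements $\psi(c^{1/Q})$ with
$\psi\in\Hom_R(S^{1/Q},N)$. Restricting $\psi$ to $R^{1/Q}$, we see that these
lie in $T_R(N)$. Conversely, each $\phi\in\Hom_R(R^{1/Q},N)$ gives such a map
$\psi(u)=\phi(b^{1/Q}u)$, and $\psi(c^{1/Q})=\phi((bc)^{1/Q})$. So the image
contains $T_{bc}(N)=T_R(N)$, which proves the claim.

Since $\Hom_R(S,R)=\C$, the first formula is the case $N=R$. Taking $N=R/\m^n$
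and passing to the limit, we obtain a surjection
$$\varprojlim_n T_S(\Hom_R(S,R/\m^n))\longrightarrow\wh{T}(R)=\tau(\wh{R}).$$
The Artin--Rees lemma, applied to a free presentation of $S$ over $R$, shows
that the natural maps $\C/\m^n\C\to\Hom_R(S,R/\m^n)$ form an isomorphism of
pro-systems of $S$-modules. Hence the source of the surjection is
$\varprojlim T_S(\C/\m^n\C)=\prod_\n\wh{T}(\C_\n)$, and the map is induced by
the inclusion $\C\wh{R}\subseteq\wh{R}$.
\end{proof}

As a first application we treat small dimensions. The essential point is the
case of an isolated singularity, for which compare \cite[Section 8]{LS2}. We
include a short proof.

\begin{prop}\label{dimtwo}
If $R$ is a local domain with $\dim R\le2$, then $\tau(R)=\tilde{\tau}(R)$ and
$\tau(\wh{R})=\tilde{\tau}(R)\wh{R}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{key} to the normalization of $R$. In view of Lemma
\ref{fin}, it suffices to prove $\wh{T}(N)=T(N)\wh{S}$ for a finitely generated
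module $N$ over a normal local domain $(S,\n)$ with $\dim S\le2$.

Let $0\ne y\in\n$. Since $S_y$ is regular, we may replace $y$ by a power and
assume that multiplication by $y$ on $S^{1/p}$ factors through a free
$S$-module. By taking roots and using induction on $e$, we see that
multiplication by $y^{1+1/p+\cdots+1/p^{e-1}}$ on $S^{1/p^e}$ does so too. So,
after we replace $y$ by $y^2$, it kills $\Ext^1_S(S^{1/Q},-)$ for all $Q$. For
large $n$, the inclusion $y^{n+1}N\to y^nN$ is $y$ times an isomorphism, and
therefore induces zero on $\Ext^1_S(S^{1/Q},-)$. Hence every map
$S^{1/Q}\to N/y^{n+1}N$ agrees modulo $y^nN$ with a map $S^{1/Q}\to N$.

Choose a system of parameters consisting of such elements, and apply this to
one parameter at a time. It follows that $\wh{T}(N)$ and $T(N)$ have the same
image in $N/\n^nN$ for every $n$.
\end{proof}

Over a Gorenstein ring we have the following lifting properties.

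\begin{lem}\label{gor}
Let $S$ be a Gorenstein domain.
\begin{enumerate}
\item If $J\subset S$ is generated by a regular sequence, then every $S$-linear
map $S^{1/Q}\to S/J$ lifts to $S$, and
$\Hom_S(S^{1/Q},J)=J\cdot\Hom_S(S^{1/Q},S)$. In particular,
$\wh{T}(S)=\tilde{\tau}(S)\wh{S}$ if $S$ is local.
\item Let $\pi\colon N'\to N$ be a surjection of finitely generated $S$-modules
with free kernel $F$. Then $\pi(T(N'))=T(N)$. If $S$ is local, then also
$\pi(\wh{T}(N'))=\wh{T}(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $S^{1/Q}$ is a maximal Cohen--Macaulay module,
$\Ext^i_S(S^{1/Q},S)=0$ for $i>0$. The Koszul resolution of $S/J$ then gives
$$\Hom_S(S^{1/Q},S/J)=\Hom_S(S^{1/Q},S)\otimes_SS/J,\qquad
\Ext^1_S(S^{1/Q},S/J)=0.$$
This proves (1), where for the last assertion we let $J$ run through a cofinal
decreasing sequence $J_n$ of parameter ideals.

The first assertion of (2) follows from $\Ext^1_S(S^{1/Q},F)=0$. Suppose that
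$(S,\n)$ is local. Choose a strictly increasing sequence of integers $m_n$ with
$F\cap\n^{m_n}N'\subseteq J_nF$, and put $N'_n=N'/(J_nF+\n^{m_n}N')$. We have
exact sequences
$$0\to F/J_nF\to N'_n\to N/\n^{m_n}N\to0.$$
Since $\Ext^1_S(S^{1/Q},F/J_nF)=0$, the maps $T(N'_n)\to T(N/\n^{m_n}N)$ are
surjective. These modules have finite length, so the map of inverse limits is
surjective as well.
\end{proof}

\section{A one-parameter family of modules of rank two}

For the rest of the paper we fix $q=p^3$, so that $q\ge8$ and $q\ge p+3$. In
this section $k$ is a perfect field containing $\F_q$.

Put $r=q^2-1$, and let $\mathcal{H}=\{x\}\cup\{y-bx\mid b\in\F_q\}$, a set of
$q+1$ linear forms in $k[x,y]$. We define
$$B=k[x,y][z_\ell\mid\ell\in\mathcal{H}]\big/(z_\ell^{\,r}-\ell\mid\ell\in\mathcal{H}),$$
graded by $\deg x=\deg y=1$ and $\deg z_\ell=1/r$. This is a two-dimensional
complete intersection. It is smooth away from $B_+$, because $p\nmid r$ and at
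most one $\ell$ vanishes at any other point. Hence $B$ is a normal Gorenstein
domain.

The perfect closure $B^\infty=\bigcup_QB^{1/Q}$ is a domain graded by the
nonnegative rational numbers. Writing $\ell^{1/r}=z_\ell$, we have elements
$\ell^e\in B^\infty$ for all nonnegative $e\in\frac1r\mathbb{Z}[1/p]$. Positive
powers of two distinct members of $\mathcal{H}$ form a regular sequence on
$B^\infty$; we refer to this as {\it coprimality}.

\begin{lem}\label{trace}
There are a rational number $\alpha>0$, a nonzero element $\theta\in B$ of
degree $\alpha$, and for each $Q$ a free generator $\Phi_Q$ of the
$B^{1/Q}$-module $\Hom_B(B^{1/Q},B)$, such that $\Phi_Q$ raises degrees by
$\alpha(1-1/Q)$ and $\Phi_Q(\theta^{1/Q})=\pm\theta$ whenever $Q$ is a power
of $q$.
\end{lem}

\begin{proof}
The form $\Omega=\prod_{\ell\in\mathcal{H}}\ell^{1/r-1}\,dx\wedge dy$ generates
the canonical module $\omega_B$, as one checks on the smooth locus. Its degree
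is $-\alpha$, where $\alpha=(q+1)(1-1/r)-2$. For $Q=p^e$, the iterated Cartier
operator $C^e\colon\omega_B\to\omega_B$ is the trace map of the $e$-th Frobenius
map, and it divides degrees by $Q$. So the formula
$\Phi_Q(b^{1/Q})\Omega=C^e(b\Omega)$ defines a generator of the required degree.

Now put
$$w=\bigl(x^{q-2}y^{q-1-p}(y-x)^{p+1}\bigr)^{1/(q-1)}\in B.$$
It has degree $2$, and its three exponents are at most $1-1/r$. Hence
$w^{-1}dx\wedge dy=\theta\Omega$ with $\theta\in B$ of degree $\alpha$. The
coefficient of $(xy)^{q-1}$ in $w^{q-1}$ is that of $xy^p$ in $(y-x)^{p+1}$,
which is $-1$. Therefore
$C^3(\theta\Omega)=w^{-1}C^3(w^{q-1}dx\wedge dy)=-\theta\Omega$.
\end{proof}

Let $S=B[t]$, with $\deg t=0$, and consider the prime ideals
$$\p=B_+S,\qquad \n_0=\p+tS,\qquad \n_1=\p+(t-1)S.$$
The ring $S$ is a three-dimensional normal Gorenstein domain, regular outside
$V(\p)$. Choose five distinct elements $b_1,\dots,b_5\in\F_q$, and put
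$$a_1=b_1,\quad a_2=b_2,\quad a_3=b_3,\quad a_4=b_4+t(b_5-b_4).$$
For $1\le i\le4$ and a vector $u=(u_1,u_2)$, we write
$$\ell_i=y-b_ix,\qquad h=\ell_1\ell_2\ell_3\ell_4,\qquad
\lambda_i(u)=u_2-a_iu_1.$$
Finally let $\mu=q/(q+1)$ and $\nu=1/(q+1)$, so that
$$\mu+\nu=1\qquad\text{and}\qquad q\nu=\mu.$$

\begin{dfn}\label{defL}
We put
$$L=\{u\in S^2\mid\lambda_i(u)\in\ell_i^{\mu}S\text{ for }1\le i\le4\},$$
and let $I\subseteq S$ be the image of $L$ under the first projection. We also
put $\delta=2\mu+\alpha$ and $\q=B_{>\delta}S$.
\end{dfn}

The ideal $I$ is nonzero, and $\q$ is $\p$-primary. By coprimality, the kernel
of $L\to I$ is the free module generated by $(0,h^\mu)$. Our goal in this
section is the following theorem.

\begin{thm}\label{main}
With the above notation, the following hold.
\begin{enumerate}
\item $\wh{T}(I_{\n_1})\subseteq\q\wh{S}_{\n_1}$, and $T(I)\subseteq\q$.
\item $\wh{T}(I_{\n_0})\not\subseteq(\q+tS)\wh{S}_{\n_0}$.
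\end{enumerate}
\end{thm}

Both parts rest on a single matrix. We let matrices act on vectors as columns,
and we denote the vector $(x,y)$ by $\mathbf{e}$.

\begin{lem}\label{matrix}
There are a $2\times2$ matrix $A$, whose entries are quadratic forms in $x,y$
with coefficients in $\F_q[t]$, and elements $\kappa_i\in\F_q[t]$ with
$\kappa_i(0)=1$, such that for every $u\in B^\infty[t]^2$ the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $Au\equiv\kappa_ix^2\lambda_i(u)\,(1,a_i)$ modulo $\ell_i$. In
particular, $\lambda_i(Au)\in(\ell_i)$.
\item $Au\equiv(xu_2-yu_1)\,\mathbf{e}$ modulo $t$.
\item The matrix $A|_{t=1}$ has nonzero determinant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta$ be the product of the ratios $(a_j-a_l)/(b_j-b_l)$ over
$1\le j<l\le4$, and let $\kappa_i$ be the product of those with $j,l\ne i$.
Then $\kappa_i(0)=1$ and $\kappa_i(1)\ne0$. Condition (i) asks that
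$$A(1,b_i)=\kappa_i\begin{pmatrix}-a_i&1\\-a_i^2&a_i\end{pmatrix}
\qquad(1\le i\le4).$$
By Lagrange interpolation, there is a quadratic form with prescribed values
$f_i$ at the four points $(1,b_i)$ if and only if
$\sum_if_i/\prod_{j\ne i}(b_i-b_j)=0$, and it is then unique. For $s=0,1,2$ we
have
$$\sum_{i=1}^4\frac{\kappa_ia_i^s}{\prod_{j\ne i}(b_i-b_j)}
=\Delta\sum_{i=1}^4\frac{a_i^s}{\prod_{j\ne i}(a_i-a_j)}=0.$$
So $A$ exists, and (ii) follows from the uniqueness at $t=0$.

Now set $t=1$ and suppose that $\det A=0$. Then $A$ is the product of a column
and a row of forms, whose degrees add up to $2$. At $(1,b_i)$ these are nonzero
multiples of $(1,a_i)$ and $(-a_i,1)$, respectively. The $a_i$ are distinct, so
neither factor is constant, and both are linear. The column then defines an
automorphism of $\mathbb{P}^1$ which fixes $b_1,b_2,b_3$ and sends $b_4$ to
$b_5$. This is impossible.
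\end{proof}

The next two lemmas concern vectors of degree less than $2\mu$ over the perfect
closure which satisfy the conditions defining $L$. There are none at $t=1$,
whereas at $t=0$ they exist to every finite order.

\begin{lem}\label{one}
Let $v\in B^\infty[t]^2$ be homogeneous of degree less than $2\mu$, and suppose
that $\lambda_i(v)\in(\ell_i^\mu,(t-1)^n)$ for all $i$. Then $v$ is divisible by
$(t-1)^n$.
\end{lem}

\begin{proof}
Suppose not, and let $w\in(B^\infty)^2$ be the first nonzero coefficient in the
expansion of $v$ in powers of $t-1$. For the rest of the proof we set $t=1$ in
$A$ and in the $\lambda_i$. Then $w$ is a nonzero homogeneous vector of degree
$d<2\mu$ with $\lambda_i(w)\in(\ell_i^\mu)$ for all $i$.

By Lemma \ref{matrix} (i), $Aw$ is divisible by each $\ell_i^\mu$, so
$Aw=h^\mu w'$ by coprimality. By (iii), $w'\ne0$. Since
$h^\mu\lambda_i(w')\in(\ell_i)$, coprimality gives
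$\lambda_i(w')\in(\ell_i^\nu)$. Let $w''$ be obtained by raising the entries of
$w'$ to the $q$-th power. As $\lambda_i$ has coefficients in $\F_q$ and
$q\nu=\mu$, we have $\lambda_i(w'')\in(\ell_i^\mu)$. Moreover,
$$\deg w''=q(d+2-4\mu)=2\mu-q(2\mu-d),$$
because $q(1-\mu)=\mu$. Repeating the passage from $w$ to $w''$, we reach a
nonzero vector of negative degree, a contradiction.
\end{proof}

Put $\rho=\prod_{\ell\in\mathcal{H}}\ell=xy^q-x^qy$ and
$$g=h^{-q/r}\prod_{\ell\in\mathcal{H}}\ell^{1/(q-1)}.$$
The exponent of each $\ell_i$ in $g$ is $1/r$, so $g\in B_+$. We have
$$g^{q-1}h^\mu=\rho\qquad\text{and}\qquad\deg g=\frac{q-1}{q+1}=2\mu-1.$$

\begin{lem}\label{zero}
For every $n\ge1$ there is a vector $v_n\in B^\infty[t]^2$ such that
$\lambda_i(v_n)\in(\ell_i^\mu,t^n)$ for all $i$ and
$$v_n\equiv g^{1-q^{1-n}}\,\mathbf{e}\pmod{t}.$$
\end{lem}

\begin{proof}
Since $\lambda_i(\mathbf{e})\equiv\ell_i$ modulo $t$, we can take
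$v_1=\mathbf{e}$. Suppose that $v_n$ is given. Let $\sigma$ be the automorphism
of $B^\infty[t]$ which fixes $t$ and is the $q$-th power map on $B^\infty$. It
commutes with $\lambda_i$, because $a_i\in\F_q[t]$. So $u=\sigma^{-1}(v_n)$
satisfies $\lambda_i(u)\in(\ell_i^\nu,t^n)$. Choose $\varepsilon_i\in B^\infty$
with $\lambda_i(u)\equiv t^n\varepsilon_i$ modulo $(\ell_i^\nu,t^{n+1})$. Since
$\kappa_ix\,(1,a_i)\equiv\mathbf{e}$ modulo $(\ell_i,t)$, Lemma \ref{matrix} (i)
gives
$$Au\equiv t^nx\varepsilon_i\,\mathbf{e}\pmod{(\ell_i^\nu,t^{n+1})}.$$

We next combine these four congruences. We have $x^3\in(\ell_i,h/\ell_i)$.
Taking $q$-th roots and using $3/q\le1$ and $\nu\le1/q$, we get
$x\in(\ell_i^\nu,(h/\ell_i)^\nu)$. So there is a multiple $\beta_i\in B^\infty$
of $(h/\ell_i)^\nu$ with $\beta_i\equiv x$ modulo $\ell_i^\nu$. The element
$\xi=\sum_i\beta_i\varepsilon_i$ satisfies $\xi\equiv x\varepsilon_i$ modulo
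$\ell_i^\nu$ for every $i$. By coprimality, there is a vector
$v_{n+1}\in B^\infty[t]^2$ such that
$$h^\nu v_{n+1}\equiv t^n\xi\,\mathbf{e}-Au\pmod{t^{n+1}}.$$

Both $\lambda_i(t^n\mathbf{e})$ and $\lambda_i(Au)$ lie in $(\ell_i,t^{n+1})$.
Hence so does $h^\nu\lambda_i(v_{n+1})$, and coprimality gives
$\lambda_i(v_{n+1})\in(\ell_i^\mu,t^{n+1})$. Finally, modulo $t$ we have
$u\equiv g^{1/q-q^{-n}}(x^{1/q},y^{1/q})$. By Lemma \ref{matrix} (ii),
$$h^\nu v_{n+1}\equiv g^{1/q-q^{-n}}(x^{1/q}y-xy^{1/q})\,\mathbf{e}
=g^{1/q-q^{-n}}\rho^{1/q}\,\mathbf{e}\pmod{t}.$$
Since $\rho^{1/q}=g^{1-1/q}h^\nu$, we conclude that
$v_{n+1}\equiv g^{1-q^{-n}}\mathbf{e}$ modulo $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $S_g$ is regular, we can choose a big test element $c=g^j$ of $S$ with
$\deg c>\alpha$. The $S$-module $B^{1/Q}[t]$ is a direct summand of $S^{1/Q}$
containing $c^{1/Q}$. We extend $\Phi_Q$ to it $k[t]$-linearly, and the
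extension freely generates $\Hom_S(B^{1/Q}[t],S)$ over $B^{1/Q}[t]$.

(1) Let $n\ge2$ and $J=(x^n,y^n,(t-1)^n)$. Consider an $S$-linear map
$\phi\colon S^{1/Q}\to L/JL$. By Lemma \ref{gor} (1), its composite with
$L/JL\to(S/J)^2$ lifts to a map $\psi\colon S^{1/Q}\to S^2$, whose image lies
in $L+JS^2$. So the image of $\lambda_i\circ\psi$ lies in
$$J_i=\ell_i^\mu S+J=(\ell_i^\mu,x^n,(t-1)^n).$$
This ideal is generated by a regular sequence, and Lemma \ref{gor} (1) gives
$\lambda_i\circ\psi\in J_i\cdot\Hom_S(S^{1/Q},S)$.

On $B^{1/Q}[t]$ we can write $\psi(u)=\Phi_Q(uv)$ with $v\in B^{1/Q}[t]^2$, and
then $\lambda_i(v)\in J_iB^{1/Q}[t]$. Since $\deg x^n>2\mu$, Lemma \ref{one}
applies to each homogeneous component of $v$ of degree less than $2\mu$. So
these components are divisible by $(t-1)^n$. The other components contribute to
$\psi(c^{1/Q})$ in degrees at least
$$2\mu+\frac{\deg c}{Q}+\alpha\Bigl(1-\frac1Q\Bigr)>\delta.$$
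Thus $\psi(c^{1/Q})\in(\q+J)S^2$. Letting $n\to\infty$, we obtain
$\wh{T}(L_{\n_1})\subseteq\q\wh{S}_{\n_1}^{\,2}$, and Lemma \ref{gor} (2) gives
$\wh{T}(I_{\n_1})\subseteq\q\wh{S}_{\n_1}$. Since $\q$ is $\p$-primary and
$\p\subset\n_1$, it follows that $T(I)\subseteq\q\wh{S}_{\n_1}\cap S=\q$.

(2) Let $W=\bigoplus_iS/\ell_i^\mu S$, and let $\Lambda\colon S^2\to W$ be the
map given by the $\lambda_i$, whose kernel is $L$. Fix $n\ge1$. By the
Artin--Rees lemma, there is $m\ge1$ with
$t^mW\cap\Lambda(S^2)\subseteq t^n\Lambda(S^2)$. Take $v_m$ as in Lemma
\ref{zero}. Let $Q\ge jq^{m-1}$ be a power of $q$ so large that $v_m$ has
entries in $B^{1/Q}[t]$ and the relations $\lambda_i(v_m)\in(\ell_i^\mu,t^m)$
hold in this ring. Define
$$\psi\colon B^{1/Q}[t]\to S^2,\qquad\psi(u)=\Phi_Q(\theta^{1/Q}uv_m),$$
and extend $\psi$ to $S^{1/Q}$ by zero on a complementary summand.

The image of $\Lambda\circ\psi$ lies in $t^mW$, so the image of $\psi$ lies in
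$L+t^nS^2$. Since $t$ is a nonzerodivisor on $W$, we have
$(L+t^nS^2)/t^nS^2=L/t^nL$. Thus $\psi$ induces an $S$-linear map
$S^{1/Q}\to L/t^nL$. The element $u_0=g^{q^{1-m}}$ is a multiple of $c^{1/Q}$ in
$B^{1/Q}$, so $\psi(u_0)$ represents an element of $T(L/t^nL)$. By Lemmas
\ref{zero} and \ref{trace},
$$\psi(u_0)\equiv\Phi_Q(\theta^{1/Q}g\,\mathbf{e})=\pm g\theta\,\mathbf{e}
\pmod{t}.$$
The first coordinate $\pm g\theta x$ is a nonzero element of $B$ of degree
$(2\mu-1)+\alpha+1=\delta$, so it does not lie in $\q+tS$.

It follows that, for every large $n$, the image of $T(I/\n_0^nI)$ in the finite
length module $S/(\q+tS)$ is nonzero. By the Mittag-Leffler condition, so is
the image of $\wh{T}(I_{\n_0})$.
\end{proof}

\begin{rmk}
Let $M$ be the Matlis dual of $I_{\n_0}$. As in the proof of Lemma \ref{fin},
$0^*_M$ is the submodule orthogonal to $T(I)$, while the union of the
$0^*_{M'}$ over the finitely generated submodules $M'\subset M$ is the
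submodule orthogonal to $\wh{T}(I_{\n_0})$. So Theorem \ref{main} gives an
Artinian module over a three-dimensional normal complete intersection in which
tight closure and finitistic tight closure differ.
\end{rmk}

\section{Failure of condition $(*)$, completion and localization}

In the three theorems of this section, $k$ is an arbitrary perfect field of
characteristic $p>0$. A finite extension of $k$ does not affect their
statements, so in the proofs we assume $\F_q\subseteq k$ and keep the notation
of Section 3. We first realize ideals of $S$ as conductors.

\begin{lem}\label{cond}
Let $\b$ be a nonzero fractional ideal of $S$, and let $S_0\subseteq S$ be a
$k$-subalgebra over which $S$ is finite. Then there are a nonzero element
$f\in S$ and a power $Q$ of $p$ such that $\C=f\b\subseteq\p$ and such that
$$R=\{s^Q\mid s\in S_0\}+\C$$
is a finitely generated $k$-algebra for which $R\subseteq S$ is a finite
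birational extension with conductor exactly $\C$.
\end{lem}

\begin{proof}
Choose nonzero elements $f_0\in S$ and $f_1\in f_0\b$ with
$f_0\b\subseteq\p$, and put $f=f_0f_1$. Then $f_1^2\in\C\subseteq f_1S$, so the
minimal primes of $\C$ have height one. Choose $Q>1$ with
$(\sqrt{\C})^{[Q]}\subseteq\C$. Since $k$ is perfect, $R$ is a $k$-subalgebra of
$S$. The ring $S$ is finite over $R$, so $R$ is finitely generated over $k$ by
the Artin--Tate lemma. The extension is birational because $\C\ne0$.

Every element of $R$ is congruent modulo $\C$ to a $Q$-th power, and hence
$R\cap\sqrt{\C}=\C$. Suppose that $sS\subseteq R$ and $s\notin\C$. Then $s$ lies
outside some minimal prime $\rr$ of $\C$. The nonzero ideal $s(S/\rr)$ consists
of $Q$-th powers, so the fraction field of $S/\rr$ is perfect. This is absurd,
since it is a function field in two variables over $k$.
\end{proof}

\begin{thm}\label{stable}
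There is a three-dimensional domain $R$, finitely generated over $k$, with the
following properties.
\begin{enumerate}
\item For every prime ideal $P$ of $R$,
$$\tau(R_P)=\tau(R)R_P\qquad\text{and}\qquad
\tau(\wh{R_P})=\tau(R)\wh{R_P}.$$
\item The module $\tau(R)/\tilde{\tau}(R)$ is nonzero and has finite length.
\end{enumerate}
\end{thm}

\begin{proof}
Put $Z=I\cap(\q+tS)$. Then $I/Z$ has finite length and is supported at $\n_0$,
and $T(I)\subseteq Z$ by Theorem \ref{main} (1). We will enlarge $I$ to a
fractional ideal $\b$ with $T(\b)\cap I=Z$.

Let $z_1,\dots,z_s$ be nonzero generators of $Z$. The ideal $\tilde{\tau}(S)$
contains a power of $\p$, so it lies in no prime of height one. By prime
avoidance we can choose nonzero $d_1,\dots,d_s\in\tilde{\tau}(S)$ such that no
height one prime contains both $d_j$ and $z_jd_1\cdots d_{j-1}$. Let $\b$ be
the image of the map
$$\pi\colon I\oplus S^s\to\mathrm{Frac}(S),\qquad
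(u,e_1,\dots,e_s)\mapsto u+\sum_{j=1}^s\frac{e_jz_j}{d_j}.$$
If $\sum_je_jz_j/d_j\in S$, then $e_j/d_j$ is regular at every height one prime
containing $d_j$. Since $S$ is normal, this shows that
\begin{equation}\tag{$\dagger$}
\sum_je_jz_j/d_j\in S\quad\Longrightarrow\quad e_j\in d_jS\text{ for all }j.
\end{equation}
Hence the kernel of $\pi$ is free: its $j$-th basis element has $u=-z_j$,
$e_j=d_j$ and all other entries zero. By Lemma \ref{gor},
$$T(\b)=T(I)+\sum_j\tilde{\tau}(S)\,\frac{z_j}{d_j},\qquad
\wh{T}(\b_\rr)=\wh{T}(I_\rr)+T(\b)\wh{S}_\rr$$
for every prime $\rr$ of $S$. The first formula gives $Z\subseteq T(\b)$,
because $d_j\in\tilde{\tau}(S)$. Together with $(\dagger)$ it also gives
$T(\b)\cap I\subseteq T(I)+Z=Z$. Thus $T(\b)\cap I=Z$.

Since $I/Z$ has finite length, there is a submodule $Z\subseteq Z'\subseteq I$
with $Z'\wh{S}_{\n_0}=\wh{T}(I_{\n_0})+Z\wh{S}_{\n_0}$. By Theorem \ref{main}
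(2), $Z'\ne Z$. Put $\ft=T(\b)+Z'$. Then $\ft/T(\b)\cong Z'/Z$ is nonzero of
finite length, and
$$\wh{T}(\b_\rr)=\ft\wh{S}_\rr\quad\text{for every prime $\rr$ of $S$.}$$
For $\rr=\n_0$ this holds by the choice of $Z'$, and for the other primes it
holds because $I_\rr=Z_\rr\subseteq T(\b)_\rr$.

Apply Lemma \ref{cond} to $\b$ and $S_0=S$. We obtain a ring $R$ with conductor
$f\b$, and exactly one prime of $S$ lies over each prime $P$ of $R$. Lemma
\ref{key}, applied to each $R_P$, gives
$$\tilde{\tau}(R)=fT(\b)\qquad\text{and}\qquad
\tau(\wh{R_P})=f\ft\,\wh{R_P}.$$
Then $\tau(R_P)=f\ft R_P$ by Lemma \ref{fin}, and $\tau(R)=f\ft$ by fact (c) of
Section 1. Both assertions follow.
\end{proof}

\begin{cor}
There is a three-dimensional domain, finitely generated over $k$, with a
completely stable test element which is not a big test element.
\end{cor}

\begin{proof}
Take any element of $\tau(R)\setminus\tilde{\tau}(R)$ in Theorem \ref{stable}.
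\end{proof}

To make the test ideal jump under completion, we glue the points $\n_0$ and
$\n_1$. The constraint at $\n_1$ then applies to all test elements of the local
ring, but only to one branch of its completion.

\begin{thm}\label{com}
There is a three-dimensional local domain $R$, essentially of finite type over
$k$, such that $\tau(R)\wh{R}\subsetneq\tau(\wh{R})$.
\end{thm}

\begin{proof}
Apply Lemma \ref{cond} to $\b=I$ and $S_0=B[t^2-t]$, and call the resulting
ring $R'$. Its conductor $\C=fI$ is contained in both $\n_0$ and $\n_1$, and
these two ideals have the same contraction to $S_0$. Hence they contract to the
same maximal ideal $\m$ of $R'$, and they are the only primes of $S$ over $\m$.
Put $R=R'_\m$. By Lemma \ref{key},
$$\tau(\wh{R})=f\wh{T}(I_{\n_0})\times f\wh{T}(I_{\n_1})
\subseteq\wh{S}_{\n_0}\times\wh{S}_{\n_1}.$$

By Lemma \ref{fin}, $\tau(R)=\tau(\wh{R})\cap R\subseteq\C R$. So an element of
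$\tau(R)$ has the form $fu$ with $u\in IS_\m$. Looking at the second factor and
using Theorem \ref{main} (1), we find that
$u\in\q\wh{S}_{\n_1}\cap S_\m=\q S_\m$. Therefore the projection of
$\tau(R)\wh{R}$ to the first factor is contained in $f\q\wh{S}_{\n_0}$. The
projection of $\tau(\wh{R})$ is not, by Theorem \ref{main} (2).
\end{proof}

\begin{thm}\label{loc}
There are a three-dimensional complete local domain $R$, with residue field
finite over $k$, and a prime ideal $P$ of height two such that some test
element of $R$ is not a test element of $R_P$.
\end{thm}

\begin{proof}
Apply Lemma \ref{cond} to $\b=I$ and $S_0=S$, and let $R$ be the completion of
the resulting ring at the contraction of $\n_0$. It is a subring of the normal
domain $\wh{S}=\wh{S}_{\n_0}$. The ideal $\p\wh{S}$ is a prime of height two,
and we put $P=\p\wh{S}\cap R$. By Proposition \ref{dimtwo}, Lemma \ref{key} and
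Theorem \ref{main} (1),
$$\tau(R_P)=\tilde{\tau}(R_P)=fT(I)R_P\subseteq f\q\wh{S}_{\p\wh{S}}.$$
On the other hand, $\tau(R)=f\wh{T}(I_{\n_0})$ contains an element $fu$ with
$u\notin\q\wh{S}$, by Theorem \ref{main} (2). The ideal $\q\wh{S}$ is
$\p\wh{S}$-primary, since $\wh{S}/\q\wh{S}=(B/B_{>\delta})[[t]]$. Hence
$fu\notin\tau(R_P)$.
\end{proof}

\end{document}
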